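# Arbitrarily fast blow-up and a continuum of blow-up rates for the mass-critical Hartree equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mass-critical Hartree equation in $\mathbb R^4$ admits no upper bound on its blow-up rate, even for Schwartz data with exactly four times the ground state mass. We also prove that every rate $(T-t)^{-\nu}$ with $\nu>1$ occurs, as does every power of growth in infinite time. The solutions consist of ground states in orbit around each other, whose concentration is governed by tidal forces.

## 1. Introduction

We study
$$i\partial_tu+\Delta u+(W*|u|^2)u=0,\qquad W(x)=|x|^{-2},\quad x\in\mathbb R^4.\tag{1.1}$$
Write $\|\cdot\|$ for the $L^2$ norm and $\mathcal S$ for the Schwartz space. The equation is locally well-posed in $H^1$ and preserves $\mathcal S$. It conserves the mass $\|u\|^2$ and the energy $E(u)=\frac12\|\nabla u\|^2-\frac14\int(W*|u|^2)|u|^2$; see [2]. Let $Q\in\mathcal S$ be the positive radial solution of $\Delta Q+(W*Q^2)Q=Q$, and put $M=\|Q\|^2$.

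**Previous results.** The pseudo-conformal image of $e^{it}Q$ blows up with $\|\nabla u\|\sim(T-t)^{-1}$. Krieger, Lenzmann and Raphaël [7] proved finite-codimensional stability of this regime. Building on Krieger, Martel and Raphaël [8], Gómez, Schmid and Wu [4] and Schmid and Wu [16] constructed multisolitons along expanding orbits of the $m$-body problem. They deduced multi-point and collision blow-up, again at the rate $(T-t)^{-1}$, and [16] raises the question of which rates are possible at large mass.

To our knowledge, no other rate has been established for (1.1), although log-log blow-up is observed numerically [18]. Bounded soliton orbits have been treated only on finite time intervals, in three dimensions, by Wu [17].

For the local mass-critical NLS, the log-log regime is well understood [14], and Kwak and Kwon [9] proved universal restrictions on how slow blow-up can be. The fastest known rates are those of Martel and Raphaël [12]: $|\log(T-t)|/(T-t)$ in finite time and $\log t$ in infinite time. Continua of rates are known for the critical gKdV equation [10, 11] and the Chern–Simons–Schrödinger equation [6]. There they are produced by a prescribed tail or radiation profile.

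**New results.** We call $u\in C([0,\infty);\mathcal S)$ an *$m$-bubble solution* if it solves (1.1), has mass $mM$, and satisfies
$$\Big\|u(t)-\sum_{j=1}^m\frac{e^{i\gamma_j(t)}}{\lambda_j(t)^2}Q\Big(\frac{\cdot-x_j(t)}{\lambda_j(t)}\Big)\Big\|\to0\qquad(t\to\infty),$$
where $\lambda_j\to0$ and $\lambda_j/|x_j-x_k|\to0$ for $k\ne j$. We write $a\simeq b$ if $a/b$ has a finite positive limit.

**Theorem 1.** Let $\Psi:[0,\infty)\to[1,\infty)$ be any nondecreasing function. There is a 4-bubble solution with $\sup_t\|xu(t)\|<\infty$ and $\|\nabla u(t)\|\ge\Psi(t)$ for all large $t$.

**Theorem 2.** The following solutions exist, each with $\|xu(t)\|\lesssim(1+t)^{1/2}$:

* (a) for every $\sigma>0$, a 4-bubble solution with $\|\nabla u(t)\|\simeq t^\sigma$;
* (b) a 4-bubble solution with $\|\nabla u(t)\|\simeq e^t$;
* (c) a 2-bubble solution with $\|\nabla u(t)\|\simeq t^{1/2}$, $x_2=-x_1$ and $|x_1(t)|\to1$.

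**Corollary 3.** Each of the following behaviours as $t\uparrow0$ is realized by a solution $u\in C([-1,0);\mathcal S)$ of mass $4M$ with $|u(t)|^2\rightharpoonup4M\delta_0$:

* $\|\nabla u(t)\|\ge\Psi(1/|t|)$, for any prescribed $\Psi$ as above;
* $\|\nabla u(t)\|\simeq|t|^{-\nu}$, for any prescribed $\nu>1$;
* $\|\nabla u(t)\|\simeq|t|^{-1}e^{1/|t|}$.

The rate $|t|^{-3/2}$ occurs already at mass $2M$.

*Proof.* For $u$ as in the theorems, $\tilde u(t,x)=t^{-2}e^{i|x|^2/4t}u(-1/t,x/t)$ solves (1.1). With $s=1/|t|$, we have $\|\nabla\tilde u(t)\|=s\|\nabla u(s)\|+O(\|xu(s)\|)$ and $\|x\tilde u(t)\|=\|xu(s)\|/s\to0$. ∎

We prove nothing about rates slower than $(T-t)^{-1}$.

**Method.** A bubble of width $\lambda$ is deformed by the tidal field of a neighbour at distance $r$. At eighth order in $\lambda/r$, this deformation yields the law $\ddot\lambda\sim\lambda^5/r^8$, with a positive constant (Section 3).

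Energy estimates with localized momenta lose too much on rotating orbits. We replace them by an $L^2$-level functional that needs no cutoffs (Sections 2 and 4). Theorem 1 then comes from four-body orbits with infinitely many arbitrarily deep near-collisions (Section 5). Theorem 2 comes from a binary of binaries (Section 6).

We use backward construction and compactness as in Merle [13], multipole expansions as in [8, 4], and topological shooting as in [3]. The idea that interactions can drive the scale is from [12]. Low-order cancellations like those in Lemma 5 appear in [17]. Lemma 4 is related to an observation of Buslaev and Perelman [1] on spectral projections. Lemma 8 follows ideas of Montgomery [15]; see also [5].

## 2. A conserved quadratic form

Put $\langle f,g\rangle=\operatorname{Re}\int f\bar g$ and $\Lambda=2+y\cdot\nabla$. The linearized operator is the real-linear self-adjoint operator
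$$Lf=-\Delta f+f-(W*Q^2)f-Bf,\qquad Bf=2\big(W*(Q\operatorname{Re}f)\big)Q.$$
We use the following facts from [7] and [4, Section 2]. The essential spectrum of $L$ is $[1,\infty)$. Its kernel is spanned by $iQ$ and the $\partial_kQ$. There is a real radial $\rho$ such that
$$L\Lambda Q=-2Q,\quad L(i|y|^2Q)=-4i\Lambda Q,\quad L(iyQ)=-2i\nabla Q,\quad L\rho=-|y|^2Q.\tag{2.1}$$
Moreover $\langle\Lambda Q,Q\rangle=0$ and $2\langle\rho,Q\rangle=\langle\Lambda Q,|y|^2Q\rangle=-\|yQ\|^2$. Finally,
$$\langle Lf,f\rangle+C_0\sum_\phi\langle f,\phi\rangle^2\ge c\|f\|_{H^1}^2,\qquad\phi\in\{Q,\ y_kQ,\ |y|^2Q,\ i\rho\}.\tag{2.2}$$
If $g\in\mathcal S$ is orthogonal to $\ker L$, the solutions of $Lf=g$ lie in $\mathcal S$. This follows by iterating $f=(1-\Delta)^{-1}(g+(W*Q^2)f+Bf)$, since $W*Q^2$ and its derivatives are $O(\langle y\rangle^{-2})$.

The Hardy and Hardy–Littlewood–Sobolev inequalities give
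$$\|W*(fg)\|_{L^\infty}\lesssim\|\nabla f\|\|\nabla g\|,\quad\|W*g\|_{L^4}\lesssim\|g\|_{L^{4/3}},\quad\|\nabla W*g\|_{L^4}\lesssim\|g\|.\tag{2.3}$$
Hence, for every permutation $(a,b,c)$ of $(1,2,3)$,
$$\|(W*(f_1f_2))f_3\|\lesssim\|f_a\|\|\nabla f_b\|\|\nabla f_c\|.\tag{2.4}$$

**Lemma 4.** There is a symmetric real-linear operator $K$ on $L^2$ such that:

1. $\|\langle y\rangle^4Kf\|_{H^1}\lesssim\|f\|$;
2. $\|f\|^2+\langle Kf,f\rangle\gtrsim\|f\|^2$;
3. if $f\in H^2$ is orthogonal to $yQ$, $|y|^2Q$ and $i\rho$, then $|\langle iBf,f\rangle-\langle iLf,Kf\rangle|\lesssim|\langle f,Q\rangle|\,\|f\|$.

*Proof.* Let $\tilde L=L+C_0\sum_\phi\langle\cdot,\phi\rangle\phi$, and let
$$H=1-\Delta-\mathcal V,\qquad\mathcal Vf=(W*Q^2)f-C_0\rho\int\rho f.$$
The operator $H$ is complex-linear and self-adjoint. It agrees with $\tilde L$ on imaginary functions, so $H\ge c$. The difference $\mathcal D=\tilde L-H$ is $-B$ plus a finite-rank operator with Schwartz range. Thus $\langle y\rangle^4\mathcal D$ is bounded on $L^2$.

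For $s\in\mathbb R$, set $R_s=(\tilde L+is)^{-1}$ and $R_s^0=(H+is)^{-1}$. Since $\langle isf,f\rangle=0$, the Lax–Milgram lemma shows that $R_s$ exists and is uniformly bounded. Also $R_s^*=R_{-s}$. The identity $R_s=R_s^0-R_s^0\mathcal DR_s$ gives $\|R_s\|\lesssim\langle s\rangle^{-1}$.

By Plancherel, $G_s=(1-\Delta+is)^{-1}$ satisfies
$$\|\langle y\rangle^kG_sf\|_{H^1}\lesssim\langle s\rangle^{-1/2}\|\langle y\rangle^kf\|,\qquad k=0,2,4.$$
We have $R_s^0=G_s(1+\mathcal VR_s^0)$, and $\mathcal V$ gains two powers of $\langle y\rangle$. So $R_s^0$ satisfies the same bounds, successively for $k=0,2,4$. Therefore $\langle y\rangle^4(R_s-R_s^0):L^2\to H^1$ has norm $O(\langle s\rangle^{-3/2})$. The operator
$$Kf=-\frac i\pi\int_{\mathbb R}(R_s-R_s^0)(if)\,ds$$
is thus symmetric and satisfies (1).

The spectral theorem gives $\int\langle R_s^0g,g\rangle ds=\pi\|g\|^2$. Hence
$$\langle(1+K)f,f\rangle=\frac1\pi\int_{\mathbb R}q_s(f)\,ds,\qquad q_s(f)=\langle R_s(if),if\rangle.$$
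With $g=R_s(if)$, we have $q_s(f)=\langle\tilde Lg,g\rangle>0$ for $f\ne0$. Since $K$ is compact, (2) follows.

Finally, $R_{\pm s}\tilde Lf=f\mp sR_{\pm s}(if)$. The derivative of $q_s$ at $f$ in the direction $-i\tilde Lf$ is therefore
$$\langle(R_s+R_{-s})\tilde Lf,if\rangle=2\langle f,if\rangle-sq_s(f)+sq_{-s}(f)=0.$$
So $\langle i\tilde Lf,(1+K)f\rangle=0$. This gives (3), because $\langle-iLf,f\rangle=\langle iBf,f\rangle$. ∎

## 3. Profiles and the tidal law

Bubble $j$ has parameters $x_j,v_j\in\mathbb R^4$, $\lambda_j>0$ and $w_j,\gamma_j\in\mathbb R$. Let $p$ denote the collection of all parameters. Define
$$\theta_{jk}=\frac{\lambda_j}{\lambda_k},\qquad\xi_{jk}=\frac{\lambda_j(x_j-x_k)}{|x_j-x_k|^2},\qquad\eta_j=\lambda_jv_j,\qquad b_j=\lambda_jw_j,$$
and the unitary maps
$$(g_jf)(x)=\lambda_j^{-2}e^{i(\gamma_j+\eta_j\cdot y/2+b_j|y|^2/4)}f(y),\qquad y=(x-x_j)/\lambda_j.$$
Drop the index $j$ for a moment. For arbitrary $\alpha,\delta\in\mathbb R$ and $\beta\in\mathbb R^4$, direct differentiation gives
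$$\lambda^2g^{-1}(i\partial_t+\Delta)g=i\lambda^2\partial_t+\Delta-(1+\alpha+\beta\cdot y+\delta|y|^2)-\mathcal M.\tag{3.1}$$
Here $\mathcal M=ic^1\cdot\nabla+ic^2\Lambda+c^3\cdot y+c^4|y|^2+c^5$, with
$$\begin{gathered}c^1=\lambda(\dot x-v),\qquad c^2=\lambda(\dot\lambda-w),\qquad c^3=\tfrac12\lambda^3\dot v-\beta-\tfrac12bc^1,\\
c^4=\tfrac14\lambda^3\dot w-\delta-\tfrac14bc^2,\qquad c^5=\lambda^2(\dot\gamma-\tfrac14|v|^2)-1-\alpha-\tfrac12\eta\cdot c^1.\end{gathered}$$
The conditions $c_j^1=\dots=c_j^4=0$ read
$$\dot x_j=v_j,\qquad\dot v_j=2\lambda_j^{-3}\beta_j,\qquad\dot\lambda_j=w_j,\qquad\dot w_j=4\lambda_j^{-3}\delta_j.\tag{3.2}$$

Regard $q=(\theta,\xi,\eta,b)$ as independent variables of weights $0,1,1,2$. We use formal series whose term of each weight is a polynomial in $q$, with real, vector or Schwartz coefficients. The symbol $O_n$ denotes a series containing only weights at least $n$.

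Let $D_j$ be $\lambda_j^2\,d/dt$ along (3.2). Explicitly, with $\zeta=\eta_k-\theta_{kl}\eta_l$,
$$\begin{gathered}D_k\theta_{kl}=\theta_{kl}(b_k-\theta_{kl}^2b_l),\qquad D_k\xi_{kl}=b_k\xi_{kl}+|\xi_{kl}|^2\zeta-2(\xi_{kl}\cdot\zeta)\xi_{kl},\\
D_k\eta_k=b_k\eta_k+2\beta_k,\qquad D_kb_k=b_k^2+4\delta_k,\end{gathered}$$
and $D_j=\theta_{jk}^2D_k$ on these variables. If $\beta=O_3$ and $\delta=O_4$, the derivation $D_j$ raises weights by at least two.

Expand
$$\frac{\lambda_j^2}{|x_j-x_k+\lambda_jz|^2}=\frac{|\xi|^2}{1+2\xi\cdot z+|\xi|^2|z|^2}=\sum_{n\ge2}P_n(\xi,z),\qquad\xi=\xi_{jk}.$$
The polynomial $P_n$ has weight $n$. It is harmonic and homogeneous of degree $n-2$ in $z$. Set
$$\alpha_j=M\sum_{k\ne j}|\xi_{jk}|^2,\quad\beta_{j,3}=-2M\sum_{k\ne j}|\xi_{jk}|^2\xi_{jk},\quad\mathcal T_j=\sum_{k\ne j}|\xi_{jk}|^2\big(4\xi_{jk}\otimes\xi_{jk}-|\xi_{jk}|^2\mathrm{Id}\big).$$
For $n=2,3,4$, the sums $M\sum_kP_n(\xi_{jk},y)$ equal $\alpha_j$, $\beta_{j,3}\cdot y$ and $My\cdot\mathcal T_jy$ respectively. The profile equations are
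$$\mathcal E_j:=iD_jV_j+\Delta V_j-V_j+\big(W*|V_j|^2+\Phi_j-\alpha_j-\beta_j\cdot y-\delta_j|y|^2\big)V_j=0,$$
where
$$\Phi_j(y)=\sum_{k\ne j}\sum_{n\ge2}\int P_n(\xi_{jk},y-\theta_{kj}y')|V_k(y')|^2dy'.$$

**Lemma 5.** There are unique formal series $V_j=Q+O_4$, $\beta_j=\beta_{j,3}+O_4$ and $\delta_j=O_4$ such that $\mathcal E_j=0$ and
$$\|V_j\|^2=M,\qquad\int y|V_j|^2=0,\qquad\langle V_j,iQ\rangle=0.\tag{3.3}$$
They are equivariant under $O(4)$ and relabelling. They satisfy $\langle iV_j,\nabla V_j\rangle=0$, $E(V_j)=O_8$, and
$$\beta_j=\beta_{j,3}+\beta_{j,9}(\theta,\xi)+O_{10},\qquad4\delta_j=\kappa_0|\mathcal T_j|^2+O_9.\tag{3.4}$$
Here $\beta_{j,9}$ has weight nine, $|\mathcal T|^2=\operatorname{tr}\mathcal T^2$, and $\kappa_0>0$ is a constant.

*Proof. Existence.* The choice $(Q,\beta_{j,3},0)$ solves all the equations modulo $O_4$. Suppose they hold modulo $O_n$, with $n\ge4$, and let $e$ be the weight-$n$ term of $\mathcal E_j$. Since $\langle\mathcal E_j,iV_j\rangle=\frac12D_j\|V_j\|^2=O_{n+2}$, we have $e\perp iQ$.

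Adding weight-$n$ terms $(T,\beta,\delta)$ changes $\mathcal E_j$ by $-LT-(\beta\cdot y+\delta|y|^2)Q+O_{n+1}$. There is a unique $\beta$ with $e-\beta\cdot yQ\perp\nabla Q$. The solutions $T$ then have the form $T^0+\delta\rho+c\cdot\nabla Q+c'iQ$. Since $\langle\rho,Q\rangle\ne0$, the constraints (3.3) at weight $n$ determine $\delta,c,c'$ uniquely. Uniqueness implies equivariance.

*The force.* By (3.3), $\sigma_k=|V_k|^2-Q^2=O_4$ annihilates affine functions. The mean value property therefore gives
$$\Phi_j=M\sum_{k,n}P_n(\xi_{jk},y)+O_8,\qquad\int\Phi_j|V_j|^2=M\alpha_j+O_8.\tag{3.5}$$
Pairing $\mathcal E_j=0$ with $iyV_j$ gives $\langle iV_j,\nabla V_j\rangle=0$. Pairing it with $\nabla V_j$ then gives
$$M\beta_j=\sum_{k,n}\iint\nabla_zP_n(\xi_{jk},y-\theta_{kj}y')\,(Q^2+\sigma_j)(y)\,(Q^2+\sigma_k)(y')\,dy\,dy'.$$
By the mean value property, the terms without $\sigma$ sum to $M\beta_{j,3}$. The other terms vanish for $n\le4$. So the next contribution has weight $5+4$. It depends only on $\theta,\xi$, since the weight-four term $T_4$ of $V_j$ is determined by $LT_4=hQ$ and (3.3), where $h=My\cdot\mathcal T_jy$.

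*The scale.* Drop the index $j$. Write $T=V-Q$ and $\tilde\Phi=\Phi-\alpha-\beta\cdot y=h+O_5$. Then
$$LT=iDT+\tilde\Phi Q-\delta|y|^2Q+O_8.$$
By (3.5), the spherical average $T^\circ$ satisfies $LT^\circ=iDT^\circ-\delta|y|^2Q+O_8$. Also $\langle T^\circ,Q\rangle=O_8$ and $\langle T^\circ,iQ\rangle=0$. Induction on the weight gives $T^\circ=O_8$ and $\delta=O_8$.

Pairing $\mathcal E=0$ with $\Lambda V$ gives
$$\delta\|yV\|^2=2E(V)+\tfrac12\int(y\cdot\nabla\tilde\Phi)|V|^2-\langle iDV,\Lambda V\rangle.$$
The last term is $O_{10}$, because $T^\circ=O_8$. Since $E(Q)=0$ and $\|V\|^2=M$, we have $2E(V)=\langle LT_4,T_4\rangle+O_9$. Harmonicity gives $\int(y\cdot\nabla\tilde\Phi)Q^2=0$, so the middle term is $2\langle hQ,T_4\rangle+O_9$. Thus
$$\delta\|yQ\|^2=3\langle LT_4,T_4\rangle+O_9.$$
The function $T_4$ is orthogonal to radial functions and to $yQ$. By (2.2), $\langle LT_4,T_4\rangle$ is a positive definite quadratic form in the traceless symmetric matrix $\mathcal T_j$. It is $O(4)$-invariant, hence a positive multiple of $|\mathcal T_j|^2$. ∎

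By Borel's lemma, choose smooth functions $V_j(q)\in\mathcal S$, $\beta_j(q)$ and $\delta_j(q)$ with these Taylor series at $(\xi,\eta,b)=0$. Averaging over $O(4)$ and relabellings makes them equivariant. From now on the symbols denote these functions, also in (3.1). Put
$$U_j=g_jV_j,\qquad U=U(p)=\sum_jU_j,\qquad\mathrm{Mod}=\sum_{j,l}|c_j^l|.$$

## 4. Backward stability

Fix $A\ge1$. Let $\lambda(t)\le\lambda_0$ and $\epsilon(t)$ be positive functions on an interval $[t_1,T]$, and let $p(t)$ be a $C^1$ path. Consider the following hypotheses.

**(H1)** $\lambda_j\sim\lambda$, $\ |\xi_{jk}|+|\eta_j|\lesssim\epsilon$, $\ |b_j|\lesssim\epsilon^2$, $\ \lambda^A\le\epsilon\le\lambda^{1/A}$, and $|x_j|\le\lambda^{-A}$.

**(H2)** $u=U(p)+f$ solves (1.1), $f(T)=0$, and $\|f\|_{H^1}\le\lambda^{30A}$. Each $f_j=g_j^{-1}f$ is orthogonal to
$$\mathcal Z=\{y_kQ,\ |y|^2Q,\ i\partial_kQ,\ i\Lambda Q,\ i\rho\}.$$

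**(H3)** $\lambda$ is $C^1$ and nonincreasing, $\int_{t_1}^T\lambda^A\lesssim1$, and $\int_t^{t'}\epsilon^4\lambda^{-2}\lesssim\log(1/\lambda(t'))$ for $t\le t'$.

Constants below depend on $A$ and on the constants in the hypotheses, but not on the interval. We take $\lambda_0$ small in terms of them. A quantity is *negligible*, written $O(\lambda^\infty)$, if it is $O_N(\lambda^N)$ for every $N$. Under (H3), integration over $[t,T]$ preserves negligibility.

**Proposition 6.** (H1) and (H2) imply $\mathrm{Mod}\lesssim\lambda^{30A}$. If (H3) also holds, then $\mathrm{Mod}$ and every Schwartz seminorm of $f$ are negligible.

*Proof.* **Step 1: the residual.** Put $\mathcal W=W*|U|^2$, $\mathcal R_j=(i\partial_t+\Delta+\mathcal W)U_j$ and $\mathcal R=\sum\mathcal R_j$. For $k\ne l$, the product $U_k\bar U_l$ is negligible in $\mathcal S$. For every $N$,
$$\lambda_j^2\mathcal W(x_j+\lambda_jy)=W*|V_j|^2+\sum_{k\ne j}\sum_{n<N}\int P_n(\xi_{jk},z)|V_k(y')|^2dy'+O(\epsilon^N\langle y\rangle^N),\tag{4.1}$$
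where $z=y-\theta_{kj}y'$. To see this, use Taylor's formula where $|\xi_{jk}||z|\le\frac12$. Elsewhere use $1\lesssim(\epsilon\langle y\rangle\langle y'\rangle)^N$ and the boundedness of $W*(\langle\cdot\rangle^N|V_k|^2)$. The expansion can be differentiated in $y$, by moving the derivatives onto $|V_k|^2$.

We have $\partial_qV_j=O(\epsilon^2)$ and $\lambda_j^2\dot q-D_jq=O(\mathrm{Mod})$. So (3.1), (4.1) and Lemma 5 give, in every Schwartz seminorm,
$$\lambda_j^2g_j^{-1}\mathcal R_j=-\mathcal M_jQ+O(\epsilon\,\mathrm{Mod}+\lambda^\infty).\tag{4.2}$$
Taking $N=4$ in (4.1) also gives
$$\lambda_j^2\mathcal W(x_j+\lambda_jy)=W*Q^2+\alpha_j+\beta_j\cdot y+\delta_j|y|^2+O(\epsilon^4\langle y\rangle^4).\tag{4.3}$$

**Step 2: modulation.** The remainder solves
$$(i\partial_t+\Delta+\mathcal W)f=-\mathcal G,\qquad\mathcal G=\psi U+\mathcal R+\mathcal N,\tag{4.4}$$
where $\psi=\sum\psi_k$, $\psi_k=2W*\operatorname{Re}(\bar U_kf)$ and $\mathcal N=\psi f+(W*|f|^2)u$. By (2.4), $\lambda^2\|\mathcal N\|\lesssim\lambda^{30A}\|f\|$. Set
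$$\mathsf e=\epsilon^4\|f\|+\sum_j|\langle f_j,Q\rangle|.$$

We claim that $\lambda^2\|\psi_kU_l\|\lesssim\mathsf e$ for $k\ne l$. Restrict $U_k$ and $U_l$ to balls of radius $c\lambda/\epsilon$ about their centres, with $c$ small. By (2.3), this costs $O(\lambda^\infty\|f\|)$. Then Taylor expand $W$ in the source variable. The terms of orders zero and one involve $\langle f_k,V_k\rangle$ and $\langle f_k,yV_k\rangle$, which are $O(\mathsf e)$. The remainder contributes $O(\epsilon^4\|f\|)$. This proves the claim, and so
$$\lambda^2\Big\|\mathcal G-\sum_k\lambda_k^{-2}g_k(Bf_k-\mathcal M_kQ)\Big\|\lesssim\mathsf e+\epsilon\,\mathrm{Mod}+O(\lambda^\infty).\tag{4.5}$$

The rescaled coordinates of distinct bubbles satisfy $\langle y_j\rangle\langle y_k\rangle\gtrsim\epsilon^{-1}$. Hence (3.1) and (4.3)–(4.5) give
$$i\lambda_j^2\partial_tf_j=Lf_j+\mathcal M_j(Q+f_j)+h_j,\qquad\|\langle y\rangle^{-4}h_j\|\lesssim\mathsf e+\epsilon\,\mathrm{Mod}+O(\lambda^\infty).\tag{4.6}$$
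Pair this with $i\zeta$ for $\zeta\in\mathcal Z$. The left side vanishes, and $\langle Lf_j,i\zeta\rangle=O(\mathsf e)$ by (2.1). With $\mathcal Z$ in the listed order, the map $(c_j^1,\dots,c_j^5)\mapsto(\langle\mathcal M_jQ,i\zeta\rangle)_\zeta$ is triangular and invertible. Therefore
$$\mathrm{Mod}\lesssim\mathsf e+O(\lambda^\infty).\tag{4.7}$$
This proves the first assertion.

**Step 3: the mass of each bubble.** Let $\mathfrak m_j=\langle f,U_j\rangle+\frac12(\|U_j\|^2-M)$. Since $\psi$ is real,
$$\dot{\mathfrak m}_j=\sum_{k\ne j}\langle i\psi U_k+i\mathcal R_k,U_j\rangle+\langle i\mathcal N,U_j\rangle-\langle f,i\mathcal R_j\rangle=O(\lambda^{30A-2}\|f\|+\lambda^\infty).$$
By (3.3), $\langle f_j,Q\rangle=\mathfrak m_j+O(\epsilon^4\|f\|+\lambda^\infty)$.

**Step 4: the $L^2$ estimate.** Assume (H3), and define
$$F=\|f\|^2+\sum_j\langle Kf_j,f_j\rangle,\qquad\mathcal F=F+\lambda^{-8A}\sum_j\mathfrak m_j^2.$$
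Let $\chi$ be the indicator function of $\{|y|\le c/\epsilon\}$. Lemma 4(1) gives $\|K-\chi K\chi\|\lesssim\epsilon^4$. The corresponding balls in $x$ are disjoint. Applying Lemma 4(2) on each of them gives $F\sim\|f\|^2$. By Step 3, $\mathsf e\lesssim\epsilon^4\mathcal F^{1/2}+O(\lambda^\infty)$.

From (4.4)–(4.7) and Lemma 4(1),
$$\tfrac12\dot F=\sum_j\lambda_j^{-2}\big(\langle iBf_j,f_j\rangle-\langle iLf_j,Kf_j\rangle\big)+O(\lambda^{-2}\mathsf e\|f\|+\lambda^\infty).$$
In the term $\langle i\mathcal M_jf_j,Kf_j\rangle$ we have moved the symmetric operator $\mathcal M_j$ onto $Kf_j$. By Lemma 4(3), the sum can be absorbed in the error term. Since $\lambda^{-8A}$ is nondecreasing, Step 3 now gives
$$\dot{\mathcal F}\ge-C\epsilon^4\lambda^{-2}\mathcal F-O(\lambda^\infty).$$
Also $\mathcal F(T)=O(\lambda(T)^\infty)$. Gronwall's inequality and (H3) yield
$$\mathcal F(t)\lesssim_N\lambda(T)^{N-C'}+\int_t^T\lambda^{N-C'},$$
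with $C'$ independent of $N$. Thus $\|f\|$ and $\mathrm{Mod}$ are negligible, and $\mathcal R$ is negligible in $\mathcal S$.

**Step 5: higher norms.** Every Schwartz seminorm of $U$ is bounded by a power of $1/\lambda$. So $\frac d{dt}E(U)=-\langle E'(U),i\mathcal R\rangle$ is negligible, and hence so is $E(u)-E(U)$. By (2.3) and (H2),
$$E(u)-E(U)=\tfrac12\|\nabla f\|^2+O(\lambda^{-2}\|f\|).$$
Thus $\|f\|_{H^1}$ is negligible.

For $k\ge2$, differentiate (4.4) up to $k$ times. In each product, apply (2.4) with the most differentiated copy of $f$ in $L^2$. For terms nonlinear in $f$, interpolate between $H^1$ and $H^k$.

Only two terms linear in $f$ carry $k$ derivatives of $f$. The term $\mathcal W\partial^kf$ drops out of the energy identity. In $(W*\operatorname{Re}(\bar U\partial^kf))U$, integrate by parts once and use (2.3). We obtain
$$\Big|\frac d{dt}\|f\|_{H^k}\Big|\lesssim\lambda^{-C_k}\big(\|f\|_{H^{k-1}}+\|f\|_{H^1}\|f\|_{H^k}\big)+O(\lambda^\infty).$$
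By induction and Gronwall's inequality, every $\|f\|_{H^k}$ is negligible.

Finally, $(i\partial_t+\Delta+W*|u|^2)f=-(W*(|u|^2-|U|^2))U-\mathcal R$ is negligible in $\mathcal S$. Commute this equation with $x^a\partial^b$. The commutator with $\Delta$ lowers $|a|$, and the commutator with the potential lowers $|b|$. Induction on $|a|$, and then on $|b|$, finishes the proof. ∎

**Existence of the decomposition.** We always solve (1.1) backwards from data $u(T)=U(p(T))$. The orthogonality conditions are $11m$ equations for $11m$ parameters. The linear system for $\dot p$ in Step 2 is invertible, so the Jacobian of these equations in $p$ is invertible wherever the bounds in (H1) and (H2) hold.

The implicit function theorem therefore continues the decomposition uniquely, in a $C^1$ way, as long as these bounds hold and slightly beyond. The decomposition depends continuously on the final data. By uniqueness and equivariance, it preserves any orthogonal symmetry of the final configuration.

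**Lemma 7.** Suppose that $u_n=U(p_n)+f_n$ satisfy (H1)–(H3) on $[0,T_n]$ with uniform constants, where $T_n\to\infty$. Suppose that their functions $\lambda$ lie between a fixed positive function and a fixed function tending to zero. Then a subsequence converges to an $m$-bubble solution $u$. Its parameters $p(t)$ are limit points of $p_n(t)$, and
$$\|\nabla u(t)\|^2=(1+o(1))\|\nabla Q\|^2\sum_j\lambda_j^{-2},\qquad\|xu(t)\|\lesssim1+\max_j|x_j|.$$

*Proof.* By Proposition 6, $u_n(0)$ is bounded in $\mathcal S$, so a subsequence converges in $\mathcal S$. The $u_n$ are bounded in $H^1$ on compact time intervals. Hence the limiting solution is global, and $u_n(t)\to u(t)$ in $H^1$.

For each $t$, the parameters $p_n(t)$ are precompact, with phases taken modulo $2\pi$. The bounds on $f_n(t)$ pass to the limit. The conclusions follow because $V_j\to Q$ and $\xi,\eta,b\to0$ as $t\to\infty$. ∎

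We also record the energy of $U$. We have $\nabla U_j=g_j(\lambda_j^{-1}\nabla V_j+\frac i2(v_j+w_jy)V_j)$. Under (H1), Lemma 5, (3.5) and (4.1) therefore give
$$E(U)=\frac M8\sum_j|v_j|^2-\frac{M^2}4\sum_{j\ne k}\frac1{|x_j-x_k|^2}+O\Big(\sum_jw_j^2+\epsilon^8\lambda^{-2}\Big).\tag{4.8}$$

## 5. Proof of Theorem 1

Let $S_i$ be the rotation by $\pi$ about the $i$th axis of $\mathbb R^3\subset\mathbb R^4$, fixing the fourth coordinate. Take four bubbles with parameters $(Sx,Sv,\lambda,w,\gamma)$, where $S\in\{\mathrm{Id},S_1,S_2,S_3\}$ and $x,v\in\mathbb R^3$. This form is preserved, by symmetry under the $S_i$ and under reflection of the fourth coordinate.

Let $d_i$ be the distance from $x=(x^1,x^2,x^3)$ to the $i$th axis, and put
$$\mathcal U=\frac M4\sum_{i=1}^3d_i^{-2},\qquad r=(2\mathcal U)^{-1/2}\sim\min_id_i,\qquad\epsilon=\lambda/r.$$
Note that $|\nabla r|\lesssim1$. The $(4,4)$ entry of $\mathcal T_j$ is $-\sum_k|\xi_{jk}|^4$, so $|\mathcal T_j|\sim\epsilon^4$. Under (H1), formula (3.4) gives, for the bubble at $x$,
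$$2\lambda^{-3}\beta=\nabla\mathcal U(x)+O(\epsilon^6r^{-3}),\qquad4\lambda^{-3}\delta\sim\lambda^5r^{-8}.\tag{5.1}$$

### 5.1. The reference orbit

Let $\Sigma$ be the unit sphere of $\mathbb R^3$ minus the six points on the axes, with the metric $\mathsf g=r^{-2}|dx|^2$. The function $\log r$ is Lipschitz for $\mathsf g$.

By the Jacobi–Maupertuis principle, the time change $dt=r^2ds$ turns a unit-speed geodesic into a solution of $\ddot x=\nabla\mathcal U$ with $|\dot x|=1/r$. The normal component of this equation holds too, since $x\cdot\ddot x=-|\dot x|^2=x\cdot\nabla\mathcal U$.

**Lemma 8.** The surface $(\Sigma,\mathsf g)$ is complete, and its curvature satisfies $-\mathsf K\sim r^2$. Given positive integers $n_1,n_2,\dots$, there is a unit-speed geodesic $\Gamma:\mathbb R\to\Sigma$ such that $r_\Gamma=r\circ\Gamma$ has the following properties, with universal constants:

1. $|(1/r_\Gamma)'|\lesssim1$;
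2. $r_\Gamma(\bar s_n)\sim1$ along a sequence $\bar s_n\to\infty$, and so $\int_0^\infty r_\Gamma^2=\infty$;
3. for each $k\ge1$ there is $s_k\ge0$ with $\int_0^{s_k}r_\Gamma^2\lesssim k$ and $r_\Gamma(s_k)^2\lesssim1/n_k$.

*Proof. Curvature.* Each end is comparable to a cylinder, so $\mathsf g$ is complete. Put $\omega_i=-\log d_i^2$ and $\pi_i=d_i^{-2}/\sum_ld_l^{-2}$. On the round sphere $\Delta\omega_i=2$. Hence
$$\mathsf K=r^2\big(1-\tfrac12\Delta\log\mathcal U\big)=-\frac{r^2}2\sum_{i<l}\pi_i\pi_l|\nabla\omega_i-\nabla\omega_l|^2.$$
Since $\sum d_i^2=2$, we have $\sum d_i^2\nabla\omega_i=0$. So the last sum in the curvature formula can vanish only where all three gradients vanish. That would force $x=0$. The sum tends to $8$ at each puncture. Thus $-\mathsf K\sim r^2$.

*Construction of $\Gamma$.* The twelve arcs of the coordinate circles are fixed by reflections, so they are complete geodesics. They cut $\Sigma$ into eight ideal triangles. In the universal cover, distinct geodesics meet at most once, and the dual graph of the lifted tiling is a trivalent tree.

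Put $n_k=1$ for $k\le0$. Choose a bi-infinite path in this tree made of blocks indexed by $k\in\mathbb Z$. Block $k$ consists of $n_k$ turns, all to the left if $k$ is even and all to the right if $k$ is odd. A geodesic segment joining interior points of two triangles of the path crosses exactly the intermediate triangles.

At each change of block, such a segment crosses an ideal quadrilateral between two sides with no common vertex. For a small universal $r_0$, no component of $\{r<r_0\}$ in this quadrilateral meets both sides. So the segment meets the compact part $\{r\ge r_0\}$ of the quadrilateral.

Let the endpoints tend to the two ends of the path. A subsequence of the segments converges to a complete geodesic $\Gamma$ that meets all these compact sets, and therefore follows the path. This proves (2), and shows that $t=\int r^2ds$ ranges over all of $\mathbb R$. Put $s=0$ at the start of block 1.

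*Proof of (3).* During block $k$, the orbit stays in the open hemisphere about one puncture, say $x^3>0$. Its longitude $\vartheta$ changes by $n_k\pi/2$. Since
$$\ddot x^3=-\tfrac M2(d_1^{-4}+d_2^{-4})x^3\tag{5.2}$$
and $d_i\le1$, Sturm comparison bounds the duration of the block by $\pi/\sqrt M$. Since $\mathsf g\ge\frac M2d\vartheta^2$, the length $\int r^{-2}dt$ of the block is $\gtrsim n_k$. This gives (3).

*Proof of (1).* We claim that $\frac{d^2}{dt^2}r^2$ is bounded. This needs proof only near a puncture, say on the third axis. Put $D=d_3^2=1-(x^3)^2$. There $|\dot x^3|\le d_3|\dot x|\lesssim1$, and $|\ddot x^3|\lesssim1$ by (5.2). So $\dot D$ and $\ddot D$ are bounded.

Moreover $r^2=\frac2MD+D^2\phi(x)$ with $\phi$ smooth, $|\dot x|\lesssim D^{-1/2}$ and $|\ddot x|\lesssim D^{-3/2}$. The claim follows. A nonnegative function $F$ on $\mathbb R$ with $\ddot F\le C$ satisfies $\dot F^2\le2CF$. Taking $F=r^2$ gives $|\dot r|\lesssim1$, which is (1). ∎

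### 5.2. Shooting along the orbit

On the universal cover, use Fermi coordinates $(s,h)$ about $\Gamma$, so that $\mathsf g=dh^2+G^2ds^2$. Here $G_{hh}=-\mathsf KG$, $G(s,0)=1$ and $G_h(s,0)=0$. For $|h|\le1$, Lemma 8 gives
$$r\sim r_\Gamma(s),\qquad G\sim1,\qquad G_h/h\sim r^2.\tag{5.3}$$

Put $\hat x=x/|x|$ and $\hat v=|x|v-(x\cdot v)\hat x$. Let $(s,h)$ be the coordinates of the continuous lift of $\hat x$. Let $\varphi$ be the angle from $\partial_s$ to $\hat v$, measured towards $\partial_h$. Set $\chi_\pm=h\pm\sin\varphi$.

Fix a large universal constant $C_1$, and then a small universal constant $w_0$. For $|\chi|\le\frac12$ and $0<\varsigma\le w_0$, prescribe at time $T$
$$\begin{gathered}s=\bar s_n,\qquad\chi_+=0,\qquad\chi_-=\chi,\qquad\cos\varphi>0,\\
|x|=r|v|=1,\qquad x\cdot v=0,\qquad\lambda=-w=\varsigma,\qquad\gamma=0.\end{gathered}$$
Solve backwards, and stop at the first time $t_*$ at which
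$$|\chi_-|=\tfrac12,\qquad\text{or}\qquad|w|=w_0,\qquad\text{or}\qquad s=0.\tag{5.4}$$
We claim that the following bounds hold strictly up to that time:
$$\begin{gathered}|x|,\ r|v|,\ r|\hat v|\in[\tfrac12,2],\qquad|\chi_+|\le\tfrac12,\qquad\lambda^6\le w_0^{1/2}r^8,\\
\lambda^4\le-w\le C_1\lambda/r^2,\qquad\|f\|_{H^1}\le\lambda^{150}.\end{gathered}\tag{5.5}$$
They are strict at $T$. We assume them on a backward interval and improve each one.

They imply that $\lambda$ is small, that $\epsilon\le\lambda^{1/4}$, and that (H1) and (H2) hold with $A=5$. Proposition 6 and (5.1) give
$$\dot x=v+O(\lambda^{100}),\quad\dot v=\nabla\mathcal U+O(\epsilon^6r^{-3}),\quad\dot\lambda=w(1+O(\lambda)),\quad\dot w\sim\lambda^5r^{-8}.\tag{5.6}$$
In particular, $\lambda$ and $|w|$ are decreasing, so $|w|\ge\varsigma$.

**(a) The bounds on $w$.** If $-w=\lambda^4$, then $\frac d{dt}(-w-\lambda^4)\le-c\lambda^5+5\lambda^7<0$. So this bound cannot be reached backwards in time. For $Y=|w|r^2/\lambda$, (5.6) gives
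$$r^2\dot Y=(1+O(\lambda))Y^2+2r\dot rY+O(\epsilon^4).$$
Here $|r\dot r|$ is bounded by a universal constant. So $\dot Y>0$ when $Y=C_1$, and the upper bound cannot be reached backwards either.

**(b) The remainder.** We have $\int\lambda^5\lesssim\int\dot w\le w_0$ and
$$\epsilon^4\lambda^{-2}\sim(\dot w/\lambda)^{1/2}\le\frac{\dot w}{|w|}+\frac{|w|}\lambda.$$
Since $|w|\ge\lambda^4$, integration gives (H3). Thus $f$ is negligible.

**(c) Radius and speed.** Conservation of energy, (4.8) and $\varsigma\le|w|$ give
$$|v|^2-2\mathcal U=O(w^2+\lambda^6r^{-8}).$$
Hence $\frac d{dt}(x\cdot v)=O(w^2+\epsilon\dot w)$. Integrating from $T$ gives $x\cdot v=O(|w|)$, and then $|x|^2=1+O(\lambda)$. Consequently
$$r(\hat x)|\hat v|=1+O(w_0^{1/2}r^2).\tag{5.7}$$
This improves the bounds on $|x|$, $r|v|$ and $r|\hat v|$.

**(d) The transverse motion.** Let a prime denote $r^2d/dt$. By (5.6),
$$\hat x'=r(\hat x)^2\hat v+O(r^2\lambda^{100}),\qquad(\hat v')^{\rm tan}=r(\hat x)^2\nabla_{S^2}\mathcal U(\hat x)+O(\epsilon^6/r).$$
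Use (5.7) and $\epsilon^6\le w_0^{1/2}r^2$. The velocity of $\hat x$, measured in $\mathsf g$, and the turning rate of $\hat v$ then differ from those of the geodesic flow by $O(w_0^{1/2}r^2)$. Up to errors of this size,
$$s'=\frac{\cos\varphi}G,\qquad h'=\sin\varphi,\qquad(\sin\varphi)'=\frac{G_h}G\cos^2\varphi.$$
In the square $|\chi_\pm|\le\frac12$, we have $|h|+|\sin\varphi|\le\frac12$, with equality on the boundary. In particular $\dot s\sim r^{-2}$.

On the sides $|\chi_+|=\frac12$ we have $h\sin\varphi\ge0$, and (5.3) gives $|\chi_+|'>0$. These sides cannot be reached backwards. On the sides $|\chi_-|=\frac12$ we have $h\sin\varphi\le0$, and so $|\chi_-|'<0$.

**(e) The size of $\lambda$.** By Lemma 8(1), $r_\Gamma(s(t))$ is Lipschitz in $t$. Fix $t$, and put $d=\min(cr(t),\lambda(t)/(4w_0))$ with $c$ small. On $[t,t+d]\cap[t,T]$, we have $r\sim r(t)$ and $\lambda\ge\lambda(t)/2$.

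If $t+d\le T$, integrating $\dot w$ gives $d\,\lambda^5r^{-8}\lesssim w_0$. So either $\lambda^5\lesssim w_0r^7$ or $\lambda^6\lesssim w_0^2r^8$. If $t+d>T$, then $r(t)\sim1$ and $\lambda(t)\le2w_0$. In every case
$$\lambda^6\lesssim w_0r^8.\tag{5.8}$$
This closes the bootstrap (5.5).

Since $\dot s\gtrsim1$ and $\lambda\ge\varsigma$, the solution reaches (5.4) in finite time. Each of the three exits is transversal, so the state at $t_*$ depends continuously on $(\chi,\varsigma)$. By (5.5),
$$|d\log\lambda/ds|\lesssim1.\tag{5.9}$$
Hence $|w|\le C(n)\varsigma$ along the trajectory. Choose $\varsigma_n>0$ so small that $C(n)\varsigma_n<w_0/2$.

On $[-\frac12,\frac12]\times[\varsigma_n,w_0]$, consider the continuous map
$$(\chi,\varsigma)\mapsto\big(\chi_-(t_*),\ |w(t_*)|-w_0/2\big).$$
Its first component equals $\pm\frac12$ when $\chi=\pm\frac12$. Its second component is negative when $\varsigma=\varsigma_n$ and positive when $\varsigma=w_0$. By the Poincaré–Miranda theorem, the map has a zero. The corresponding trajectory must stop at $s=0$, with $|w|=w_0/2$.

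Translate time so that $t_*=0$. We obtain solutions on $[0,T_n]$ with
$$t\sim\int_0^{s(t)}r_\Gamma^2.$$
By Lemma 8(2), $T_n\to\infty$, and $s(t)$ is bounded on compact time intervals uniformly in $n$. By (5.5), $\lambda(0)\gtrsim w_0r_\Gamma(0)^2$. With (5.9), this bounds $\lambda(t)$ below independently of $n$.

By Lemma 8(3), (5.8) and the monotonicity of $\lambda$,
$$\lambda(t)\lesssim n_k^{-2/3}\qquad\text{for }t\ge Ck.$$
Choose $n_k\ge(k\Psi(k^2))^{3/2}$. Lemma 7 gives a 4-bubble solution with bounded $\|xu(t)\|$, and with $\|\nabla u(t)\|\gtrsim k\Psi(k^2)$ for $Ck\le t\le C(k+1)$. For large $k$, this lower bound exceeds $\Psi(t)$. ∎

## 6. Proof of Theorem 2

The notation of Section 5 is not used here. Fix $0\le a<2\mu$. For $m=2$, assume $\mu=a$. For $m=4$, assume
$$a^2\le M,\qquad|\mu^2-a^2|\le M/2.\tag{6.1}$$
Define $\tau$ by $dt=e^{2a\tau}d\tau$, and let a prime denote $d/d\tau$. Put $\epsilon=e^{-\mu\tau}$ and $\lambda=e^{a\tau}\epsilon^2$. Since $\epsilon^4\lambda^{-2}dt=d\tau$, (H3) holds for large $A$. Set
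$$X_j=e^{-a\tau}x_j,\qquad Y_j=e^{a\tau}v_j-aX_j,\qquad l_j=e^{-a\tau}\lambda_j,\qquad k_j=e^{a\tau}w_j-al_j.$$
Under (H1) and (H2), Proposition 6 gives
$$X_j'=Y_j,\quad Y_j'=a^2X_j+2l_j^{-3}\beta_j,\quad l_j'=k_j,\quad k_j'=a^2l_j+4l_j^{-3}\delta_j\tag{6.2}$$
up to negligible errors. We omit such errors below, since all changes of variables cost only fixed powers of $\epsilon$.

### 6.1. Coordinates

For $m=4$, write $X_{1,2}=Z\pm z$ and $Y_{1,2}=Y\pm\zeta$. Bubbles 3 and 4 are the images of bubbles 1 and 2 under $x\mapsto-x$. For $m=2$, write $X_1=z$ and $Y_1=\zeta$, and let bubble 2 be the image of bubble 1. In that case the variables $Z,Y$ are omitted throughout, and there is only one independent scale.

Write $z=rn$ and $\zeta=sn+(h/r)\tilde n$, where $n,\tilde n$ are orthonormal and $r,h>0$.

Identify $\mathbb R^4$ with $\mathbb C^2$, with complex structure $\mathsf J$, and fix a unit vector $e$. Let $\Pi$ be the orthogonal projection onto a complex line, chosen so that
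$$|\Pi e|^2=\tfrac12+(\mu^2-a^2)/M.$$
Put $\mathsf B=a^2\mathrm{Id}$ if $m=2$. If $m=4$, put $\Omega=\sqrt{M-a^2}$ and
$$\mathsf B(Z)=a^2\mathrm{Id}-\frac M{2|Z|^4}\Big(\mathrm{Id}-4\frac{Z\otimes Z}{|Z|^2}\Big).$$
In both cases, $\mathsf b(Z)=\frac12\operatorname{tr}(\mathsf B\Pi)$ is invariant under $Z\mapsto e^{\vartheta\mathsf J}Z$ and satisfies $\mathsf b(e)=\mu^2$. Define
$$\mathsf N=n\otimes n-\tfrac12\Pi,\qquad I=\epsilon^{-4}\big(h^2-\tfrac M2-r^4\operatorname{tr}(\mathsf B\mathsf N)\big),$$
and
$$\mathsf w=(\hat Z,\hat Y,\hat r,\hat s,I,\hat l_j,\hat k_j)=\Big(e^{-\Omega\tau\mathsf J}Z,\ e^{-\Omega\tau\mathsf J}Y,\ \frac r\epsilon,\ \frac s\epsilon,\ I,\ \frac{l_j}{\epsilon^2},\ \frac{k_j}{\epsilon^2}\Big).$$
Let $\kappa=12\kappa_0/2^8$, define $\ell>0$ by $\kappa\ell^4=4\mu^2-a^2$, and set
$$\mathsf w_*=(e,\ \Omega\mathsf Je,\ 1,\ -\mu,\ 0,\ \ell,\ -2\mu\ell).$$

At a final time $\bar\tau$, we take $\gamma_j=0$ and let $(n,\tilde n)$ be a fixed orthonormal basis of the range of $\Pi$. Each value of $\mathsf w$ near $\mathsf w_*$ then determines the final data, continuously.

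We solve backwards for $\tau\ge\tau_0$, where $\tau_0$ is large, as long as $\mathsf w$ stays in a small fixed neighbourhood of $\mathsf w_*$. There (H1) holds for large $A$. By Proposition 6, the bound on $f$ in (H2) is never saturated. All constants below are independent of $\tau_0$ and $\bar\tau$.

### 6.2. Averaging

**Lemma 9.** There is a function $\mathsf k=O(\epsilon^2)$, smooth in $\tau$ and the parameters, such that $(\mathsf w-\mathsf k)'=\mathsf V(\mathsf w)+O(\epsilon)$. Here $\mathsf V$ is the autonomous vector field
$$\begin{gathered}\hat Z'=-\Omega\mathsf J\hat Z+\hat Y,\qquad\hat Y'=-\Omega\mathsf J\hat Y+a^2\hat Z-M\hat Z/|\hat Z|^4,\\
\hat r'=\mu\hat r+\hat s,\qquad\hat s'=\mu\hat s+I/\hat r^3+\mathsf b(\hat Z)\hat r,\qquad I'=4\mu I,\\
\hat l_j'=2\mu\hat l_j+\hat k_j,\qquad\hat k_j'=2\mu\hat k_j+a^2\hat l_j+\kappa\hat l_j^5/\hat r^8,\end{gathered}$$
and $\mathsf V(\mathsf w_*)=0$.

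*Proof.* The last assertion follows by substitution.

Within a binary, $\xi_{jk}$ is parallel to $n$ and has length $l_j/(2r)$. Between different binaries, $\xi_{jk}=O(\epsilon^2)$. Setting these latter variables to zero changes $\beta_{j,9}$ by $O(\epsilon^{10})$, and makes it parallel to $n$ by equivariance. Likewise $|\mathcal T_j|^2=12(l_j/2r)^8+O(\epsilon^9)$. So (3.4) and (6.2) give
$$k_j'=a^2l_j+\kappa l_j^5/r^8+O(\epsilon^3),$$
$$Y_j'=a^2X_j-4M\sum_{k\ne j}\frac{X_j-X_k}{|X_j-X_k|^4}+O(\epsilon^3)\,n+O(\epsilon^4),$$
where the coefficient of $n$ is a scalar. In particular $Y'=a^2Z-MZ/|Z|^4+O(\epsilon^2)$. This proves all the equations except those for $\hat s$ and $I$.

For $m=4$, the other binary contributes $\frac M8\nabla_z(|Z+z|^{-2}+|Z-z|^{-2})$ to $\zeta'$. Taylor expansion gives
$$\zeta'=-\frac{Mn}{2r^3}+\mathsf F,\qquad\mathsf F=\mathsf Bz+\nabla_zP(Z,z)+O(\epsilon^3)\,n+O(\epsilon^4).$$
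Here $P$ is a quartic form in $z$ with coefficients smooth in $Z$, and $P=0$ if $m=2$. In polar variables,
$$r'=s,\quad s'=\frac{h^2-M/2}{r^3}+n\cdot\mathsf F,\quad h'=r\,\tilde n\cdot\mathsf F,\quad n'=\frac h{r^2}\tilde n,\quad\tilde n'=-\frac h{r^2}n+O(\epsilon^2).$$
Therefore
$$(h^2)'=2r^3n'\cdot\mathsf F=r^4\operatorname{tr}(\mathsf B\mathsf N')+\big(2r^6P(Z,n)\big)'+O(\epsilon^5).$$
Put $\mathsf C=\epsilon^{-4}(4r^3s\mathsf B+r^4\,d\mathsf B(Z)Y)$. We obtain
$$\begin{aligned}I'&=4\mu I-\operatorname{tr}(\mathsf C\mathsf N)+\big(2\epsilon^{-4}r^6P(Z,n)\big)'+O(\epsilon),\\
\hat s'&=\mu\hat s+I/\hat r^3+\mathsf b(\hat Z)\hat r+\operatorname{tr}(2\hat r\mathsf B\mathsf N)+O(\epsilon^2).\end{aligned}$$

It remains to average $\mathsf N$. The derivative of $n\otimes n+\tilde n\otimes\tilde n$ is $O(\epsilon^2)$. Integrating from $\bar\tau$ shows that this projection equals $\Pi+O(\epsilon^2)$. Hence
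$$\mathsf N=\Xi'+O(\epsilon^2),\qquad\Xi=-\frac{r^2}{4h}(n\otimes\tilde n+\tilde n\otimes n)=O(\epsilon^2).$$
The matrices $\mathsf C$ and $2\hat r\mathsf B$ are bounded, and so are their derivatives. So we may take $\mathsf k$ to have $\hat s$-component $\operatorname{tr}(2\hat r\mathsf B\Xi)$, $I$-component $2\epsilon^{-4}r^6P(Z,n)-\operatorname{tr}(\mathsf C\Xi)$, and all other components zero. ∎

### 6.3. Shooting

Choose $\varkappa\in(0,1)$ such that $\mathsf A=d\mathsf V(\mathsf w_*)+\varkappa\mu\,\mathrm{Id}$ has no eigenvalue on the imaginary axis. Put $\omega=\epsilon^{-\varkappa}(\mathsf w-\mathsf w_*-\mathsf k)$. While $\omega$ stays bounded, Lemma 9 gives
$$\omega'=\mathsf A\omega+O(\epsilon^\varkappa+\epsilon^{1-\varkappa}).$$
Split $\omega=\omega_++\omega_-$ along the spectral subspaces $E_\pm$ of $\mathsf A$ on which the eigenvalues have positive and negative real part. Use adapted Euclidean norms. For $\tau_0$ large and $|\omega_+|,|\omega_-|\le3$, we have $|\omega_+|'>0$ when $|\omega_+|=1$, and $|\omega_-|'<0$ when $|\omega_-|=1$.

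Take final data $\mathsf w(\bar\tau)=\mathsf w_*+\epsilon^\varkappa\omega^0$, with $\omega^0\in E_-$ and $|\omega^0|\le2$. Then $\omega(\bar\tau)=\omega^0+O(\epsilon)$. Going backwards, $|\omega_+|$ cannot reach $1$ while $|\omega_-|\le1$.

Suppose that for every $\omega^0$ there is a largest $\tau_*\in[\tau_0,\bar\tau]$ with $|\omega_-(\tau_*)|\ge1$. By transversality, the map $\omega^0\mapsto\omega_-(\tau_*)$ is continuous. It never vanishes, and on the sphere $|\omega^0|=2$ it is within $O(\epsilon)$ of the identity. This contradicts Brouwer's theorem.

So for every $\bar\tau$ there is a solution on $[\tau_0,\bar\tau]$ with $|\mathsf w-\mathsf w_*|\lesssim\epsilon^\varkappa$. Put $t=0$ at $\tau_0$, and let $\bar\tau\to\infty$. Lemma 7 gives an $m$-bubble solution with
$$\|\nabla u\|=\big(\sqrt m\,\|\nabla Q\|/\ell+o(1)\big)e^{(2\mu-a)\tau},\qquad\|xu\|\lesssim e^{a\tau}.$$
If $a>0$, then $e^{2a\tau}\simeq t$, so $\|\nabla u\|\simeq t^{\mu/a-1/2}$.

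For (a), take $m=4$ and $\mu=(\sigma+\frac12)a$, with $a>0$ small enough for (6.1). For (b), take $m=4$, $a=0$ and $0<\mu^2\le M/2$, and rescale $u$ to make the exponent equal to one. For (c), take $m=2$ and $\mu=a>0$. In this last case $|x_1|=e^{a\tau}r=\hat r\to1$. ∎

## References

1. V. S. Buslaev, G. S. Perelman, *On the stability of solitary waves for nonlinear Schrödinger equations*, Amer. Math. Soc. Transl. Ser. 2, 164 (1995).
2. T. Cazenave, *Semilinear Schrödinger Equations*, Courant Lecture Notes 10, 2003.
3. R. Côte, Y. Martel, F. Merle, *Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations*, Rev. Mat. Iberoam. 27 (2011).
4. J. Gómez, T. Schmid, Y. Wu, *Multisoliton solutions and blow up for the $L^2$-critical Hartree equation*, Arch. Ration. Mech. Anal., to appear; arXiv:2501.18398.
5. C. Jackman, J. Meléndez, *Hyperbolic shirts fit a 4-body problem*, arXiv:1610.08165.
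6. K. Kim, S. Kwon, S.-J. Oh, *Blow-up dynamics for radial self-dual Chern–Simons–Schrödinger equation with prescribed asymptotic profile*, preprint.
7. J. Krieger, E. Lenzmann, P. Raphaël, *On stability of pseudo-conformal blowup for $L^2$-critical Hartree NLS*, Ann. Henri Poincaré 10 (2009).
8. J. Krieger, Y. Martel, P. Raphaël, *Two-soliton solutions to the three-dimensional gravitational Hartree equation*, Comm. Pure Appl. Math. 62 (2009).
9. B. Kwak, S. Kwon, *A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schrödinger equation*, arXiv:2602.21968.
10. Y. Martel, F. Merle, P. Raphaël, *Blow up for the critical gKdV equation III: exotic regimes*, arXiv:1209.2510.
11. Y. Martel, D. Pilod, *Continuum of finite point blowup rates for the critical generalized Korteweg–de Vries equation*, arXiv:2601.20801.
12. Y. Martel, P. Raphaël, *Strongly interacting blow up bubbles for the mass critical NLS*, Ann. Sci. Éc. Norm. Supér. 51 (2018).
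13. F. Merle, *Construction of solutions with exactly $k$ blow-up points for the Schrödinger equation with critical nonlinearity*, Comm. Math. Phys. 129 (1990).
14. F. Merle, P. Raphaël, *Profiles and quantization of the blow up mass for critical nonlinear Schrödinger equation*, Comm. Math. Phys. 253 (2005).
15. R. Montgomery, *Fitting hyperbolic pants to a three-body problem*, arXiv:math/0405014.
16. T. Schmid, Y. Wu, *On soliton clusters and collision blow up for the $L^2$-critical Hartree equation*, arXiv:2606.30640.
17. Y. Wu, *Finite-time stability of two-soliton solutions of the Hartree equation with elliptic trajectories*, arXiv:2607.01806.
18. K. Yang, S. Roudenko, Y. Zhao, *Stable blow-up dynamics in the $L^2$-critical and $L^2$-supercritical generalized Hartree equation*, Stud. Appl. Math. 145 (2020).
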